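\documentclass[10pt, a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\fa{{\mathfrak a}}
\def\fo{{\mathfrak o}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\con{{\rm con}}
\def\Zur{\breve{\Z}_p}

\title{Ordinary primes for almost all hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The explicit $p$-adic formulas for the unit roots of a hypersurface apply at those primes where its Hasse--Witt matrix is invertible. Conjecturally there are always infinitely many such primes. We prove this for almost all integral Laurent polynomials with a given Newton polytope. We also prove that almost all projective hypersurfaces of given degree and dimension over $\Q$, and almost all hyperelliptic curves of given genus, have ordinary reduction at a set of primes of upper density close to $1$. These statements follow from a theorem about arbitrary smooth projective families. Outside a fixed closed subset, the exceptional fibres of height at most $T$ lie on subvarieties of smaller monodromy, whose total degree is bounded by a power of $\log T$.
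\end{abstract}

\maketitle

\tableofcontents

\section{Invertibility of Stienstra's matrices as $p$ varies}\label{sec:intro}

Let $\Delta\subset\R^N$ be a lattice polytope of dimension $N\ge2$ whose set $J$ of interior lattice points is not empty. To a Laurent polynomial
\[
\Lambda(x)=\sum_{u\in\Delta\cap\Z^N}a_u\,x^u,\qquad a_u\in\Z,
\]
and a prime $p$ one attaches Stienstra's matrices~\cite{St}
\[
(\alpha_s)_{u,v\in J}=\text{ the coefficient of } x^{p^sv-u}\text{ in }\Lambda(x)^{p^s-1}.
\]
Vlasenko~\cite{V} proved that the quotients $\alpha_s\,\alpha_{s-1}^{-1}$ converge $p$-adically, provided that
\begin{equation}\label{HW}
\det\alpha_1\not\equiv0 \mod p .
\end{equation}
The eigenvalues of the limit are the unit roots of Frobenius on the hypersurface $\Lambda=0$; see~\cite{V} for double covers and~\cite{HLYY,BV} for the general case.

Suppose now that $\Lambda$ is fixed and $p$ varies. Does~\eqref{HW} hold infinitely often? This is a case of the conjecture that a smooth projective variety over a number field has infinitely many primes of ordinary reduction. For abelian varieties the conjecture is attributed to Serre, and its version for Hasse--Witt matrices is the weak ordinarity conjecture of Musta\c t\u a and Srinivas~\cite{MS}. We prove it for almost all hypersurfaces.

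In the following theorem $M$ is the number of coefficients of the polynomials under consideration, and \emph{the box} is the set of such polynomials with integral coefficients of absolute value at most $T$, where $T\ge8$. Constants depend only on $\Delta$, or on $N$ and $d$.

\begin{theorem}\label{thm:hyp}
\begin{itemize}
\item[(i)] For all but $O\bigl(T^{M-1}(\log T)^C\bigr)$ Laurent polynomials $\Lambda$ in the box, the primes satisfying~\eqref{HW} have upper density at least $1-1/\log T$.
\item[(ii)] Consider forms $F(X_0,\dots,X_N)$ of degree $d$. For all but $O\bigl(T^{M-1}(\log T)^C\bigr)$ forms in the box, the hypersurface $F=0$ is smooth and its primes of ordinary reduction have upper density at least $1-1/\log T$.
\item[(iii)] Let $d>N\ge4$. There is a dense Zariski open set $U$ of complex forms of degree $d$, independent of $T$, such that the exceptions to \textup{(ii)} lying in $U$ fall into at most $(\log T)^C$ orbits of ${\rm GL}_{N+1}(\C)$.
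\end{itemize}
\end{theorem}

For instance, the box contains about $(2T)^{126}$ quintic threefolds. Away from a fixed closed subset, those with only finitely many ordinary primes represent at most $(\log T)^C$ complex varieties.

Theorem~\ref{thm:hyp} is a consequence of a statement about arbitrary families. Let $K\subset\C$ be a number field and let $S$ be a smooth, geometrically irreducible $K$-variety of dimension $m\ge1$. We assume that $S$ is locally closed in a projective space, so that its points have an absolute logarithmic height $h$ and its subvarieties have a degree. Let $\pi:X\to S$ be smooth and projective with geometrically connected fibres. The \emph{monodromy group} of an irreducible subvariety $Z\subseteq S_\C$ is the Zariski closure of the image of the fundamental group of the smooth locus of $Z$, acting on the cohomology of a fibre. We say that $Z$ has \emph{smaller monodromy} if this group has smaller dimension than that of $S_\C$. In particular $Z\neq S_\C$.

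Spread the family out over $\fo=\cO_K[1/N_0]$. If $N_0$ is divisible enough, the Hodge and conjugate spectral sequences of every fibre $Y$ in characteristic $p$ degenerate. Thus $H^j_{dR}(Y)$ carries the decreasing Hodge filtration $F^\bullet$ and the increasing conjugate filtration $F^\con_\bullet$, and $F^{a+1}$ and $F_a^\con$ have complementary dimensions. Call $Y$ \emph{$(j,a)$-ordinary} if $F^{a+1}\cap F^\con_a=0$. For $a=0$ this says that the Hasse--Witt matrix on $H^j(Y,\cO_Y)$ is invertible. The variety $Y$ is \emph{ordinary} if and only if it is $(j,a)$-ordinary for all $j$ and $a$. In our situation this is equivalent to the equality of its Newton and Hodge polygons in every degree~\cite[IV.4.13]{IR}.

Fix one of these properties: either ordinarity, or $(j,a)$-ordinarity for one pair $(j,a)$. Let $t$ be a closed point of $S$ with residue field $K(t)$, and let $\fq$ be a prime of $K(t)$ at which $t$ is integral, lying over a prime $\fp$ of $\fo$. We call $\fq$ \emph{exceptional for $t$} if the general fibre of the family modulo $\fp$ has the property, while $X_t$ modulo $\fq$ does not. Put
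\[
\nu(t,P)=\sum_{\fq\text{ exceptional for }t,\ \ {\rm N}\fq\le P}\log{\rm N}\fq .
\]
The same sum over all primes of $K(t)$ is asymptotic to $P$.

\begin{theorem}\label{thm:fam}
There are a dense open subset $S^\circ\subseteq S$ and a constant $C$ with the following property. For every $B\ge2$ and every $P\ge P_0(B)$, the closed points $t\in S^\circ$ such that
\begin{equation}\label{exc}
[K(t):\Q]\le B,\qquad h(t)\le B,\qquad \nu(t,P)\ge P/B
\end{equation}
are contained in a union of subvarieties of smaller monodromy, the sum of whose degrees is at most $B^C$.
\end{theorem}

It is essential that the bound does not depend on $P$. Counting non-ordinary fibres modulo $p$ shows that most members of a box are ordinary at most of the primes which are small in terms of the size of the box. Such a count says nothing about what happens when the box is fixed and $p\to\infty$.

The conjecture is known for elliptic curves, abelian surfaces~\cite{Og,Sa} and K3 surfaces~\cite{BZ}, and for various abelian varieties with a small Mumford--Tate group or extra endomorphisms~\cite{Pi,Fi,WZ}. These proofs compare the divisibility of a Frobenius trace by $p$ with the Weil bound, which gives no contradiction for a typical motive of weight at least $3$. Very recently Wang, Yi and Zhang~\cite{WYZ} showed by a determinant argument that a positive proportion of primes are ordinary for Ramanujan's discriminant. Much more is known about the \emph{general} fibre of a family modulo $p$, see for example~\cite{Il1,GP,AS,Zhu}, and Theorem~\ref{thm:fam} turns such results into results over number fields. We do not know of an abelian variety over $\Q$ of dimension $g\ge3$ with $\ell$-adic monodromy group ${\rm GSp}_{2g}$, or of a quintic threefold over $\Q$ with full symplectic $\ell$-adic monodromy, for which the conjecture has been established in the literature. Our theorems do not settle it for any variety prescribed in advance, and they give upper density rather than density.

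Here is the idea of the proof. The Hasse invariant at $\fp$ is the value $u_\fp(\omega)$ of a \emph{horizontal} linear form $u_\fp$, of degree $O(p)$, on a section $\omega$ which does not depend on $\fp$. If $t$ reduces to a non-ordinary $\F_p$-point, then $(x,x',\xi)=(t,t,\omega(t))$ satisfies
\[
x'\equiv x^p,\qquad u_\fp(x,\xi)\equiv0 ,
\]
and both equations are preserved by differentiation in $x$. Together they have codimension high enough that one polynomial $s(x,x',\xi)$ with small integral coefficients vanishes on their solutions for all $p$ in a long range at once. The product formula then makes $s$ vanish to high order, in characteristic zero, along a flat section at each point satisfying~\eqref{exc}. A zero estimate shows that there are few such points.

For a single prime, an auxiliary polynomial in $x$, $x^p$ and the solutions of a differential equation is the form of Stepanov's method due to Mit'kin~\cite{Mi} and Heath-Brown~\cite{HB}; see also~\cite{GW}. Combining information from many primes through the product formula is the principle behind the algebraicity theorems of the Chudnovskys~\cite{CC}, Andr\'e~\cite{An89} and Bost~\cite{Bo}. The use of vanishing theorems in zero estimates goes back to Esnault and Viehweg~\cite{EV}.

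The geometric input is collected in Section~\ref{sec:GM}. The polynomial is constructed in Section~\ref{sec:main}, the zero estimate is proved in Section~\ref{sec:zero}, and Theorem~\ref{thm:fam} follows in Section~\ref{sec:proof}. We deduce Theorem~\ref{thm:hyp} in Section~\ref{sec:hyp}.

\section{Three lemmas on the Gauss--Manin connection}\label{sec:GM}

A prime which is exceptional for ordinarity is exceptional for one of finitely many pairs $(j,a)$, and in Theorem~\ref{thm:fam} we may multiply $B$ by a constant. Hence it is enough to treat one pair $(j,a)$, which we now fix. We may shrink $S$ and change its embedding, as this distorts $1+h$ and degrees by bounded factors. We may enlarge $N_0$ and count in $\nu(t,P)$ only primes of degree one. Indeed, only finitely many $t$ satisfy the first two conditions in~\eqref{exc}, and for each of them these operations change $\nu(t,P)$ by $o(P)$. From now on $C$ denotes constants, not always the same, which depend only on the family and on the choices made in this section.

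We thus assume that $S={\rm Spec}\,R$, where $R$ is smooth over $\fo$ with geometrically integral fibres, and that $R$ has \'etale coordinates $z_1,\dots,z_m$. The dual derivations $\partial_i$ act on all modules with connection. We assume that the relative Hodge and de Rham cohomology modules are free, that the Hodge spectral sequence degenerates, and that all primes not dividing $N_0$ are unramified in $K$ and large compared with $\dim X$. Let $\cH=H^j_{dR}(X/S)$, let $f$ be the rank of $F^{a+1}\cH$, which we may assume positive, and put
\[
V=\textstyle\bigwedge^f\cH .
\]
The last non-zero step $F^bV$ of the Hodge filtration of $V$ is the line $\det F^{a+1}\cH$. Let $\omega$ be a generator of it, and let $G$ be the identity component of the monodromy group of $S_\C$.

We will use Deligne's theorem~\cite[1.12--1.13]{De87} that a polarizable variation of Hodge structure on a smooth complex variety decomposes, as a complex variation, into a sum
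\begin{equation}\label{dec}
\textstyle\bigoplus_i U_i\otimes M_i ,
\end{equation}
where the $U_i$ are pairwise non-isomorphic irreducible local systems and the $M_i$ are constant complex Hodge structures.

For $w\ge0$ let $V_w\subseteq V_K^{\otimes w}$ be the $R_K$-span of all the derivatives $\partial^\alpha(\omega^{\otimes w})$. It is a subbundle with connection, made of symmetric tensors in $V_1^{\otimes w}$. So $V_w^\vee$ is a quotient of the module of forms of degree $w$ on $V_1$.

\begin{lemma}\label{lem:irr}
The complex fibres of $V_w$ are irreducible representations of $G$. The sum $\cA_K=\bigoplus_{w\geq 0} V_w^\vee$ is a quotient ring of ${\rm Sym}\,V_1^\vee$, and its complex fibres are integral domains.
\end{lemma}

\begin{proof}
Pass to a finite \'etale cover of $S_\C$ with monodromy group $G$, and decompose $V^{\otimes w}$ there as in~\eqref{dec}. The last step of its Hodge filtration is the line spanned by $\omega^{\otimes w}$. Having rank one, this step lies in $U_i\otimes\ell$ for a single $i$ and a constant line $\ell\subseteq M_i$. Therefore $V_w=U_i\otimes\ell$, which is irreducible.

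It follows that the fibre of $V_w$ at $x$ is spanned by the tensors $(g\,\omega(x))^{\otimes w}$, $g\in G$. Hence the kernel of ${\rm Sym}\,V_1^\vee\to\cA_K$ at $x$ is the ideal of the cone over the orbit $G\,\omega(x)$. This ideal is prime because $G$ is connected.
\end{proof}

Since $V_K$ is semisimple, $V_1$ is the image of a horizontal idempotent $e$. After shrinking $S$ and enlarging $N_0$, we can arrange the following.
\begin{itemize}
\item The idempotent $e$ is defined over $R$, and its image is free, with coordinates $\xi_1,\dots,\xi_r$. The image $\cA$ of $R[\xi_1,\dots,\xi_r]$ in $\cA_K$ is flat over $R$ with geometrically integral fibres. Let $y\ge1$ be the dimension of these fibres.
\item The ring $R$ is generated over $\fo$ by $x_1,\dots,x_n$, and the elements $x_1,\dots,x_m,\xi_1,\dots,\xi_y$ of $\cA$ are algebraically independent.
\item There is an integer $c\ge1$ such that, for $i>y$, the element $\xi_i^c$ is a form of degree $c$ over $R$ in $\xi_1,\dots,\xi_y,\xi_i$, of degree less than $c$ in $\xi_i$. For $i>m$, the element $x_i^c$ is a polynomial over $\fo$ in $x_1,\dots,x_m,x_i$ of total degree at most $c$, of degree less than $c$ in $x_i$.
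\end{itemize}
The last two items are Noether normalization, achieved by generic linear changes of the $\xi_i$ and then of the $x_i$. Heights and degrees will refer to the embedding $S\subset\A^n$ given by the $x_i$. The $\partial_i$ act on $\cA$ as commuting derivations, and elements of $\cA$ can be evaluated at $(t,\omega(t))$ for any point $t$ of $S$.

We write $\Zur$ for the ring of Witt vectors of $\overline\F_p$. For $x\in S(\Zur)$ the module $\cH_x$ carries the crystalline Frobenius $\Phi$. We recall Mazur's theorem (\cite[8.26]{BO}, \cite[II.2]{FM}): if $(h_l)$ is a basis of $\cH_x$ adapted to the Hodge filtration, with $h_l$ of level $i_l$, then the elements $p^{-i_l}\Phi(h_l)$ form a basis of $\cH_x$, and those with $i_l\le i$ span $F^\con_i$ modulo $p$.

\begin{lemma}\label{lem:u}
After enlarging $N_0$, there is an integer $\kappa$ with the following property. Let $\fp$ be a prime of $\fo$ with residue field $\F_p$, modulo which the general fibre is $(j,a)$-ordinary. Then there is a linear form $u_\fp=\sum_iu_i\,\xi_i$ with $u_i\in R/\fp R$ such that:
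\begin{itemize}
\item[(i)] $\partial_1u_\fp=\dots=\partial_mu_\fp=0$, and the fibre at $\tau\in S(\overline\F_p)$ is $(j,a)$-ordinary if and only if $u_\fp(\tau,\omega(\tau))\ne0$;
\item[(ii)] the $u_i$ are polynomials of degree at most $\kappa p$ in $x_1,\dots,x_n$;
\item[(iii)] the $u_i$ have no common zero.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Modulo $\fp$, the conjugate filtration consists of horizontal subbundles. The Cartier isomorphism identifies its graded pieces with the Frobenius pull-backs of the graded pieces of $F^\bullet$, with their canonical connections (\cite[\S7]{Ka70}, \cite[\S\S2--3]{Ka72}). We obtain a horizontal surjection
\begin{equation}\label{udef}
u:\ V/\fp V\longrightarrow\det(\cH/F^\con_a)\simeq{\rm Frob}^*(\det F^{a+1}\cH)=(R/\fp R)\cdot{\rm Frob}^*\omega .
\end{equation}
The function $u(\omega)$ vanishes exactly where $F^{a+1}\cap F_a^\con\ne0$. Let $u_\fp$ be the restriction of $u$ to the image of $e$.

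(ii) Let $\overline S$ be the normalization of the closure of $S$ in $\P^n_\fo$. For almost all $\fp$ its reduction is normal, and the finitely generated ring $\bigoplus_iH^0(\overline S,\cO(i))$ commutes with reduction. An element of $R/\fp R$ with poles of order at most $i$ along the boundary divisors is then a polynomial of degree at most $Ci$. So it suffices to bound the poles of the $u_i$ by $Cp$.

Fix a boundary divisor of $\overline S_K$. By the semistable reduction theorem~\cite{KKMS}, there are a smooth variety $S'$, a smooth divisor $E\subset S'$ and a dominant quasi-finite map $S'\to\overline S_K$ with these properties: $E$ dominates the given divisor, $S'\setminus E$ maps to $S_K$, and the pull-back of $X$ extends to a projective family with semistable reduction along $E$. Shrink $S'$ around the generic point of $E$ and spread out. The logarithmic Hodge and de Rham cohomology modules are then free and commute with base change, and the Hodge spectral sequence degenerates. Modulo $\fp$ the conjugate spectral sequence degenerates as well, and the Cartier isomorphism takes the same form as before~\cite{Stb,Il2}.

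Hence~\eqref{udef} is regular along $E$ when written in bases of the logarithmic modules. The matrices comparing these bases with ours do not depend on $\fp$, and both they and their inverses have poles of order at most $C$. Frobenius pull-back multiplies such an order by $p$. So the $u_i$ have poles of order at most $C(p+1)$ along $E$ modulo $\fp$. For almost all $\fp$ this divisor dominates every component of the reduction of the given boundary divisor, and (ii) follows.

(iii) By assumption $u_\fp\ne0$. It is therefore enough to show that the vanishing of $u\circ e$ at the reduction of $x\in S(\Zur)$ does not depend on $x$. By Mazur's theorem, the operator $\Psi=p^b\Phi^{-1}$ maps $V_x$ onto $\sum_ip^{b-i}F^iV_x$, and modulo $p$ it has the same kernel as $u$. Put $e'_x=\Phi^{-1}e_x\Phi$, so that $\Psi e_x=e'_x\Psi$. Then $u\circ e$ vanishes at the reduction of $x$ if and only if
\begin{equation}\label{crit}
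p^{\,b-i-1}\,e'_x(F^iV_x)\subseteq V_x\quad\text{ for all }0\le i\le b .
\end{equation}

Let $\cE$ be the finite-dimensional $K$-algebra of horizontal endomorphisms of $V_K$. We claim that $e'_x$ is the value at $x$ of an element $e'\in\cE\otimes_KK_\fp$ independent of $x$. Let $Y$ be the fibre product of $2f$ copies of $X$ over $S$, and let $\overline Y$ be a smooth projective compactification of $Y$, spread out over $\fo$. By the K\"unneth formula and Poincar\'e duality, ${\rm End}(V)$ is a direct factor of the relative cohomology of $Y/S$, up to a Tate twist. By the global invariant cycle theorem~\cite[4.1.1]{De71}, restriction followed by projection gives a surjection ${\rm res}:H^*_{dR}(\overline Y_K)\to\cE$. Write $e={\rm res}(\eta)$. Pull-back along $Y_x\to\overline Y$ commutes with the crystalline Frobenius, which is a linear automorphism of $H^*_{dR}(\overline Y_K)\otimes K_\fp$ since $K_\fp=\Q_p$. So we can take for $e'$ the element ${\rm res}(\Phi^{-1}\eta)$, multiplied by the power of $p$ coming from the Tate twist.

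Next, decompose $V$ on $S_\C$ as in~\eqref{dec}, so that $\cE\otimes\C=\prod_l{\rm End}(M_l)$. If $F^{b_l}U_l$ is the last non-zero Hodge step of $U_l$, then an element of ${\rm End}(M_l)$ kills a fibre of $F^iV$ exactly when it kills $F^{i-b_l}M_l$. This condition is the same for all fibres. Hence, if $\cE_i$ is the quotient of $\cE$ by the annihilator of $F^iV$, the map
\[
\cE_i\otimes_KR_K\longrightarrow{\rm Hom}(F^iV_K,V_K)
\]
is injective on every fibre. Choose a lattice in $\cE_i$ and enlarge $N_0$ so that this map is a split injection over $R$. Then~\eqref{crit} says that for each $i$ the image of $p^{b-i-1}e'$ in $\cE_i\otimes K_\fp$ is integral. This does not involve $x$.
\end{proof}

The last lemma is a standard estimate of Dwork--Robba type (compare~\cite{DR,An89}), whose short proof we include. Define matrices $Y_\alpha$ over $R_K$ by $\partial^\alpha\xi=\alpha!\,Y_\alpha\,\xi$, where $\xi$ is the column of the $\xi_i$.

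\begin{lemma}\label{lem:den}
If $p\nmid N_0$ and $\alpha\ne0$, then $p^{\,fj\lfloor\log_p|\alpha|\rfloor}\,Y_\alpha$ has entries in $R\otimes\Z_{(p)}$.
\end{lemma}

\begin{proof}
Since $R/pR$ is reduced, integrality can be tested at the points $x\in S(\Zur)$. Centre the coordinates $z$ at $x$. The series $\sum Y_\alpha(x)z^\alpha$ is the matrix of parallel transport on a horizontal direct summand of $V$, so it suffices to bound the matrix $Y(z)$ of parallel transport on $V$ itself. Lift Frobenius to $\Zur[[z]]$ by $z_i\mapsto z_i^p$, acting by the usual automorphism $\sigma$ on $\Zur$. The crystalline Frobenius of $V$ is then given by an integral matrix $\Phi(z)$, and $p^{fj}\Phi(0)^{-1}$ is integral. Its horizontality means that
\[
Y(z)=\Phi(z)\,Y^\sigma(z^p)\,\Phi(0)^{-1}.
\]
The coefficients of $Y$ in degrees less than $p$ are integral, because $\alpha!$ is then a unit. By induction on $s$, this identity shows that those in degrees less than $p^{s+1}$ become integral after multiplication by $p^{fjs}$.
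\end{proof}

\section{Main lemma on an auxiliary polynomial}\label{sec:main}

Let $B$ be an integer, and set
\begin{equation}\label{par}
W=B^{5m+3},\qquad D=\lfloor P/B^5\rfloor,\qquad k=4\deg(S)\,D .
\end{equation}
Throughout, $P$ is large in terms of $B$. We introduce new variables $x'=(x'_1,\dots,x'_n)$, which the $\partial_i$ treat as constants. For a polynomial $s(x,x',\xi)$ and a closed point $t$ of $S_K$ we write $s_t=s(x,t,\xi)\in\cA\otimes K(t)$.

\begin{lemma}\label{lem:main}
Let $B\ge B_0$ and $P\ge P_0(B)$, and let $\Sigma$ be a non-empty set of closed points satisfying~\eqref{exc}. Then there is a polynomial
\[
s\in\Z[x_1,\dots,x_m,\ x_1',\dots,x_n',\ \xi_1,\dots,\xi_y],
\]
of degree at most $D$ in $x$ and at most $W$ in $x'$, and homogeneous of some degree $w\le W$ in $\xi$, such that:
\begin{itemize}
\item[(i)] $s_t\ne0$ for at least one $t\in\Sigma$;
\item[(ii)] $(\partial^\alpha s_t)(t,\omega(t))=0$ for all $t\in\Sigma$ and all $|\alpha|<k$.
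\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi_\Sigma(L)$ be the dimension of the space of polynomials over $K$ in $n$ variables of degree at most $L$, modulo those vanishing on $\Sigma$. For positive integers $i$ and $L$ we have
\begin{equation}\label{doub}
\chi_\Sigma(iL)\le i^n\chi_\Sigma(L).
\end{equation}
Indeed, $\chi_\Sigma(L)$ counts the standard monomials of degree at most $L$ for a graded monomial order. A divisor of a standard monomial is standard, and the map $x^\gamma\mapsto x^{\lfloor\gamma/i\rfloor}$ has fibres of size at most $i^n$.

Put $\chi=\chi_\Sigma(W)$, and choose $\chi$ monomials in $x'$ of degree at most $W$ which are linearly independent on $\Sigma$. Let $\cM$ be the set of their products with a monomial in $x_1,\dots,x_m$ of degree at most $D$ and a monomial in $\xi_1,\dots,\xi_y$ of degree at most $W$. Then
\begin{equation}\label{unk}
\#\cM\ge C^{-1}D^m\,W^y\,\chi .
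\end{equation}
Since $x_1,\dots,x_m,\xi_1,\dots,\xi_y$ are algebraically independent, every non-zero integral combination of elements of $\cM$ satisfies (i).

\medskip
\emph{Step 1: the conditions at one prime.} Let $\fp$ be a prime as in Lemma~\ref{lem:u}, with $k<p\le P$. Let $\Sigma_\fp\subseteq S(\F_p)$ be the set of reductions of the points of $\Sigma$ at their exceptional primes of degree one over $\fp$. Consider the ring
\[
\cB_\fp=\prod_{\tau\in\Sigma_\fp}\cA\big/\bigl(\fp,\ (x_1-\tau_1)^p,\dots,(x_n-\tau_n)^p\bigr).
\]
Each factor is flat over an Artinian local quotient of $R$. Its closed fibre is a domain, in which $u_\fp\neq0$ by Lemma~\ref{lem:u}(iii). Filtering by the powers of the maximal ideal, we see that $u_\fp$ is not a zero divisor in $\cB_\fp$. Note also that $x_i^p=\tau_i$ in the factor with index $\tau$.

For $0\le i\le W$ let $\cB_\fp(i)\subseteq\cB_\fp$ be the $\F_p$-span of the monomials of degree at most $(2W+\kappa i)p$ in $x_1,\dots,x_n$ and at most $W+i$ in $\xi_1,\dots,\xi_r$. We claim that
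\begin{equation}\label{dimB}
\dim\cB_\fp(W)\le C\,p^m\,W^y\,\chi .
\end{equation}
First apply the relations for $\xi_l^c$, $l>y$. Each application lowers the total degree in $\xi_{y+1},\dots,\xi_r$ and raises the degree in $x$ by at most $C$. Then apply the relations for $x_l^c$, $l>m$, which do not raise the degree. Thus $\cB_\fp(W)$ lies in the span of the monomials of degree at most $CWp$ in $x$ and $2W$ in $\xi$ in which $x_{m+1},\dots,x_n,\xi_{y+1},\dots,\xi_r$ have exponents less than $c$. Write the exponent of $(x_1,\dots,x_m)$ as $\beta+p\gamma$ with $0\le\beta_l<p$, so that $|\gamma|\le CW$. The factor $x^{p\gamma}$ is the function $\tau\mapsto\tau^\gamma$ on $\Sigma_\fp$. These functions span a space of dimension at most $\chi_\Sigma(CW)$, because a linear relation on $\Sigma$ can be scaled so as to reduce to a non-trivial relation on $\Sigma_\fp$. There are at most $Cp^mW^y$ possibilities for the rest of the monomial, and~\eqref{dimB} follows from~\eqref{doub}.

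By~\eqref{dimB} there is an $i<W$ with $\dim\cB_\fp(i+1)-\dim\cB_\fp(i)\le Cp^mW^{y-1}\chi$. Multiplication by $u_\fp$ is injective, and it maps $\cB_\fp(i)$ into $\cB_\fp(i+1)$ by Lemma~\ref{lem:u}(ii). Hence the image of $\cB_\fp(i+1)$ in $\cB_\fp/u_\fp\cB_\fp$ has dimension at most $Cp^mW^{y-1}\chi$. The substitution $x'=x^p$ sends $\cM$ into $\cB_\fp(0)$, as $D+Wp\le2Wp$. We conclude that the image of
\begin{equation}\label{redmap}
\Z\cM\longrightarrow\cB_\fp/u_\fp\cB_\fp,\qquad s\longmapsto s(x,x^p,\xi),
\end{equation}
has dimension at most $Cp^mW^{y-1}\chi$ over $\F_p$.

\medskip
\emph{Step 2: the choice of $s$.} Let $Q$ be the product of the cardinalities of the images of the maps~\eqref{redmap}, over all primes $\fp$ of Step~1. By Chebyshev's estimate, $\log Q\le CP^{m+1}W^{y-1}\chi$. The box principle gives a non-zero $s\in\Z\cM$ in the kernel of all these maps, with coefficients of absolute value at most $Q^{1/\#\cM}$. The maps respect the grading by the degree in $\xi$, so we may replace $s$ by one of its non-zero homogeneous components. Let $\|s\|$ be the sum of the absolute values of its coefficients. By~\eqref{unk} and~\eqref{par},
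\begin{equation}\label{size}
\log\|s\|\le C\,P\,\frac{(P/D)^m}{W}+\log\#\cM\le C\,P/B^3 .
\end{equation}

Fix $t\in\Sigma$ and $|\alpha|<k$, and put
\[
\theta=\frac1{\alpha!}\,(\partial^\alpha s_t)(t,\omega(t))\in K(t).
\]
We assume $\theta\neq0$ and estimate its height from both sides.

\medskip
\emph{Step 3: a lower bound.} Let $\fq$ be an exceptional prime for $t$ of norm $p$, where $k<p\le P$. Let $\fp$ be the prime below it and $\tau$ the reduction of $t$. By the choice of $s$, the reduction $s(x,\tau,\xi)$ of $s_t$ belongs to the ideal
\[
\bigl(u_\fp,\ (x_1-\tau_1)^p,\dots,(x_n-\tau_n)^p\bigr)\subset\cA/\fp\cA .
\]
By Lemma~\ref{lem:u}(i), this ideal is stable under the $\partial_i$ and its elements vanish at $(\tau,\omega(\tau))$. As $\alpha!$ is prime to $p$, the number $\theta$ has positive valuation at $\fq$. The primes of norm at most $k$ contribute at most $2Bk$ to $\nu(t,P)$. So for large $B$ the product formula gives
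\begin{equation}\label{low}
h(\theta)=h(1/\theta)\ge\frac{\nu(t,P)-2Bk}{[K(t):\Q]}\ge\frac{P}{2B^2}.
\end{equation}

\medskip
\emph{Step 4: an upper bound.} Lift the $\partial_i$ to derivations of the polynomial ring $\fo[x,\xi]$ preserving the degree in $\xi$. Each of them raises the degree in $x$ by at most $C$. So $\partial^\alpha s$ is represented by a polynomial of total degree at most $Ck$ whose coefficients have denominators dividing $N_0^{Ck}$. At every archimedean place the absolute values of these coefficients sum to at most $(Ck)^{|\alpha|}\|s\|$, and $(Ck)^{|\alpha|}/\alpha!\le\exp(mCk)$. Therefore, at every place $v$ of $K(t)$,
\begin{equation}\label{triv}
|\theta|_v\le c_v^{\,k}\,\max(1,|t|_v)^{Ck}\cdot
\begin{cases}\|s\|,& v\mid\infty,\\ |\alpha!|_v^{-1},& v\nmid\infty .\end{cases}
\end{equation}
Here $|\cdot|_v$ extends a standard absolute value of $\Q$, we have $1\le c_v\le C$, and $c_v=1$ at the finite places prime to $N_0$.

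Call a rational prime $p$ \emph{bad} if it divides $N_0$ or if $t$ fails to be integral at some place over $p$. By~\eqref{exc} there are at most $CB^2$ bad primes. For each of them $\log|\alpha!|_p^{-1}\le k\log p/(p-1)\le k$. Hence, by~\eqref{triv}, the places over $\infty$ and over the bad primes contribute at most $\log\|s\|+CB^2k$ to $h(\theta)$.

Now let $v$ lie over a prime $p$ which is not bad. The number $\theta$ is the coefficient of $z^\alpha$ in $s(x(z),t,\xi(z))$, where
\[
x(z)=\sum_\beta\frac{\partial^\beta x}{\beta!}(t)\,z^\beta,\qquad\xi(z)=\sum_\beta Y_\beta(t)\,\omega(t)\,z^\beta .
\]
The series $x(z)$ is $v$-integral, since the coordinates $z$ are \'etale. Each term of $\theta$ involves at most $W$ coefficients of $\xi(z)$ with non-zero indices $\beta_1,\beta_2,\dots$, and $\sum|\beta_i|\le k$. As $\lfloor\log_pl\rfloor\le l/p$ for $l\ge1$, Lemma~\ref{lem:den} gives
\[
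\log|\theta|_v\le C\min\Bigl(W\log k,\ \frac{k\log p}{p}\Bigr),
\]
and $|\theta|_v\le1$ if $p>k$. Use the first term of the minimum for $p\le k/W$ and the second for $k/W<p\le k$. Since $k\ge W^2$, the estimates of Chebyshev and Mertens bound the total contribution of these places by $Ck\log W$. With~\eqref{par} and~\eqref{size} we get
\[
h(\theta)\le\log\|s\|+Ck\,(B^2+\log W)\le C\,P/B^3 .
\]
For $B\ge B_0$ this contradicts~\eqref{low}. Thus $\theta=0$, which proves (ii).
\end{proof}

\section{A zero estimate}\label{sec:zero}

In this section everything is over $\C$. We identify the part of degree $w$ of $\cA\otimes\C$ with the sections of $V_w^\vee$.

\begin{lemma}\label{lem:zero}
Let $w\ge0$ and $\mu\ge1$, and let $\rho$ be the rank of $V_w$. Let $D$ be large in terms of $w$ and $\mu$, and put $k=4\deg(S)D$. Let $\cS$ be a vector space of dimension at most $\mu$ of sections of $V_w^\vee$, each represented by a polynomial of degree at most $D$ in $x$. Then the points $t\in S(\C)$ for which there is a non-zero $s\in\cS$ with
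\begin{equation}\label{van}
(\partial^\alpha s)(t,\omega(t))=0\quad\text{ for all }|\alpha|<k
\end{equation}
lie on subvarieties of smaller monodromy, the sum of whose degrees is at most $C(\mu\rho)^m$.
\end{lemma}

\begin{proof}
We may assume $\cS\ne0$. Put $l=k/2$. Regard $\cS$ as a constant vector space, so that $E=\cS\otimes_\C V_w$ is a bundle with connection, of rank $q\le\mu\rho$. Define linear forms $\varphi_\alpha$ on $E$ by $\varphi_\alpha(s\otimes v)=\langle\partial^\alpha s,v\rangle$. For a section $\varepsilon$ of $E$ we have
\begin{equation}\label{leib}
\partial_i\bigl(\varphi_\alpha(\varepsilon)\bigr)=\varphi_{\alpha+1_i}(\varepsilon)+\varphi_\alpha(\partial_i\varepsilon),
\end{equation}
where $1_i$ is the $i$th basis vector. Let $E_i(t)$ be the common kernel of the $\varphi_\alpha$ with $|\alpha|\le i$ in the fibre of $E$ at $t$. Let $\fa$ be the ideal of $q\times q$ minors of the map $(\varphi_\alpha)_{|\alpha|\le l}$, so that its zero set is $\{t:E_l(t)\ne0\}$. Finally, choose generators of the module $V_w$, and let $c_w$ bound the degrees in $x$ of their coordinates.

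\medskip
\emph{Step 1: every irreducible subvariety $Z$ of the zero set of $\fa$ has smaller monodromy.} At the general point of $Z$ we have $q+1$ non-zero spaces $E_{l-q}\supseteq\dots\supseteq E_l$ of dimension at most $q$. So there are an $i\ge l-q$ and a smooth dense open subset $Z'\subseteq Z$ over which $E_i=E_{i+1}$ is a non-zero subbundle. Let $\varepsilon$ be a local section of it, and differentiate the identities $\varphi_\alpha(\varepsilon)=0$, $|\alpha|\le i$, along a vector field on $Z'$. Since $\varepsilon$ lies in $E_{i+1}$, formula~\eqref{leib} shows that the derivative of $\varepsilon$ lies in $E_i$. Thus $E_i$ is a flat subbundle of $E|_{Z'}$.

Suppose that $Z$ does not have smaller monodromy. Then the monodromy group of $Z'$ contains $G$, and $V_w|_{Z'}$ is irreducible by Lemma~\ref{lem:irr}. By Schur's lemma, $E_i$ contains $s\otimes V_w$ for some non-zero $s\in\cS$. This means that the section $s$ vanishes to order greater than $l-q$ at the points of $Z'$. Pairing $s$ with a suitable generator of $V_w$, we get a non-zero function on $S$ of degree at most $D+c_w$ with a zero of order greater than $l-q$. By B\'ezout's theorem this order is at most $\deg(S)(D+c_w)$. As $l=2\deg(S)D$, we have a contradiction for large $D$.

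Taking $Z=S$, we see in particular that $\fa\ne0$.

\medskip
\emph{Step 2: degree and multiplicity of $\fa$.} The values of the $\varphi_\alpha$, $|\alpha|\le l$, on generators of $E$ have degree at most $D+Cl+c_w$. Hence, for large $D$, the ideal $\fa$ is generated by polynomials of degree at most an integer $\delta\le Cql$.

Let $t$ and $s$ satisfy~\eqref{van}, and let $v$ be the flat section of $V_w$ near $t$ with $v(t)=\omega(t)^{\otimes w}$. Then $\varphi_\alpha(s\otimes v)=\partial^\alpha\langle s,v\rangle$, and~\eqref{van} says that the function $\langle s,v\rangle$ vanishes to order at least $k$ at $t$. Complete $s\otimes v$ to a local frame of $E$. In this frame the matrix of $(\varphi_\alpha)_{|\alpha|\le l}$ has a column which vanishes to order at least $k-l=l$. So every element of $\fa$ vanishes at $t$ to order at least $l$.

\medskip
\emph{Step 3: lowering the degree.} Fix a smooth projective compactification $\widetilde S$ of $S$ which maps to $\P^n$, and let $L$ be the pull-back of the hyperplane class. Fix a very ample divisor $A$ such that $A-L$ and $A-K_{\widetilde S}$ are base point free. The generators of $\fa$, viewed as sections of $\cO(\delta L)$, generate an ideal sheaf $\tilde\fa$ extending $\fa$, and $\tilde\fa\otimes\cO(\delta A)$ is globally generated.

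Consider the multiplier ideal $\cJ=\cJ(\tilde\fa^{\,m/l})$. We use three standard facts~\cite[Chapter~9]{La}. First, $\cJ$ is trivial outside the zero set of $\tilde\fa$. Secondly, it is non-trivial at every point where $\frac ml\,{\rm ord}(\tilde\fa)\ge m$, hence at all the points $t$ of Step~2. Thirdly, by Nadel's theorem, $\cJ\otimes\cO(K_{\widetilde S}+iA)$ has no higher cohomology for $i>\delta m/l$. By Castelnuovo--Mumford regularity this sheaf is globally generated for $i>\delta m/l+m$.

As $\delta m/l\le Cq$, the zero set of $\cJ$ is cut out by sections of $\cO(iA)$ for some $i\le Cq$. By B\'ezout's inequality the degrees of its irreducible components with respect to $A$, and a fortiori with respect to $L$, sum to at most $Cq^m$. The components which meet $S$ have smaller monodromy by Step~1.
\end{proof}

\section{Proof of Theorem 2}\label{sec:proof}

Let $S^\circ$ be the open subset obtained in Section~\ref{sec:GM}. We may assume that $B$ is an integer with $B\ge B_0$. Define $W$, $D$ and $k$ by~\eqref{par}. Take $P$ so large that Lemma~\ref{lem:main} applies, and that Lemma~\ref{lem:zero} applies with $\mu=(W+1)^n$ and every $w\le W$.

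Let $\Sigma$ be a non-empty set of points satisfying~\eqref{exc}, and let $s$ be the polynomial given by Lemma~\ref{lem:main}. Let $\cS$ be the complex span of the coefficients of $s$ as a polynomial in $x'$. It has dimension at most $\mu$, and it contains $s_t$ for every $t\in\Sigma$ and every $K$-embedding of $K(t)$ in $\C$. The rank of $V_w$ is at most $(W+1)^r$. By Lemma~\ref{lem:main}(ii) and Lemma~\ref{lem:zero}, the points $t\in\Sigma$ with $s_t\ne0$ lie on subvarieties of smaller monodromy of total degree at most $C(W+1)^{m(n+r)}$.

It remains to deal with $\Sigma'=\{t\in\Sigma:s_t=0\}$. The coefficients of $s$ as a polynomial in $x$ and $\xi$ are polynomials in $x'$ of degree at most $W$. They all vanish on $\Sigma'$, and by Lemma~\ref{lem:main}(i) they do not all vanish on $\Sigma$. Hence
\[
\chi_{\Sigma'}(W)<\chi_\Sigma(W)\le(W+1)^n .
\]
We start with the set of all points satisfying~\eqref{exc} and repeat the argument with $\Sigma'$ in place of $\Sigma$. After at most $(W+1)^n$ steps no points are left. The total degree of the subvarieties we have used is at most $C(W+1)^{n+m(n+r)}$, which is bounded by a fixed power of $B$. \qed

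\section{The case of hypersurfaces}\label{sec:hyp}

We first specialize Theorem~\ref{thm:fam} to families over open subsets of an affine space.

\begin{corollary}\label{cor:box}
Let $K=\Q$ and let $S$ be open in $\A^M$. Assume that the general fibre modulo $p$ is ordinary for all large $p$. Consider the points $t\in S$ with integral coordinates of absolute value at most $T$.
\begin{itemize}
\item[(i)] For all but $O\bigl(T^{M-1}(\log T)^C\bigr)$ of them, the ordinary primes of $X_t$ have upper density at least $1-1/\log T$. The exceptions in $S^\circ$ lie on subvarieties of smaller monodromy of total degree at most $(\log T)^C$.
\item[(ii)] There is an $\epsilon>0$ such that
\[
\limsup_{P\to\infty}\ \frac1{T^M}\sum_t\frac{\#\{p\le P:\ X_t\text{ is not ordinary at }p\}}{\#\{p\le P\}}=O(T^{-\epsilon}).
\]
\end{itemize}
The same holds with $(j,a)$-ordinarity in place of ordinarity.
\end{corollary}

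\begin{proof}
A proper subvariety of $\A^M_\C$ of degree $\delta$ contains at most $\delta\,(2T+1)^{M-1}$ of our points. In particular the complement of $S^\circ$ contains $O(T^{M-1})$ of them.

For (i) take $B=\log T$. If $t$ is an exception, its non-ordinary primes have lower density greater than $1/B$, so that $\nu(t,P)\ge P/B$ for all large $P$. There are finitely many points $t$, hence one large value of $P$ serves for all the exceptions. Now apply Theorem~\ref{thm:fam}.

For (ii) take $B=T^{1/(C+1)}$, with $C$ from Theorem~\ref{thm:fam} and $T$ large. For each large $P$, all but $O(B^CT^{M-1})=O(T^M/B)$ points have $\nu(t,P)<P/B$. For these points the proportion of non-ordinary primes up to $P$ is $O(1/B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
(i) Choose a smooth projective toric variety $\P$ whose fan refines the normal fan of $\Delta$. The polynomials $\Lambda$ are the sections of a big and globally generated line bundle $\cL$ on $\P$. Over a dense open subset $S\subset\A^M$ their zero loci $X_\Lambda$ form a smooth projective family with connected fibres. The sequence $0\to\cL^{-1}\to\cO_\P\to\cO_{X_\Lambda}\to0$ identifies $H^{N-1}(X_\Lambda,\cO)$ with $H^N(\P,\cL^{-1})$, which has the basis $\{x^{-u}:u\in J\}$. Modulo $p$, Frobenius becomes the map $g\mapsto\Lambda^{p-1}g^p$, whose matrix is $\alpha_1$. Thus~\eqref{HW} is the condition of $(N-1,0)$-ordinarity.

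By Corollary~\ref{cor:box} we only need to know that $\det\alpha_1$ is a non-zero polynomial in the $a_u$ modulo $p$. This is known~\cite{AS,HLYY}, and can be seen as follows. Give $a_u$ the weight $|u|^2$, the square of the Euclidean norm. A monomial $a_{u_1}\cdots a_{u_{p-1}}$ in the entry $(\alpha_1)_{u,v}$ satisfies $u+u_1+\dots+u_{p-1}=pv$. By strict convexity its weight is at least $p|v|^2-|u|^2$, with equality only if $u$ and all the $u_i$ equal $v$. Hence the part of lowest weight of $\det\alpha_1$ is $\prod_{u\in J}a_u^{p-1}$.

(ii) Illusie~\cite{Il1} proved that the general complete intersection of any multidegree is ordinary in every characteristic. So Corollary~\ref{cor:box} applies to the family of smooth hypersurfaces, and equally to that of smooth complete intersections.

(iii) Consider the variation of Hodge structure on the primitive middle cohomology. Baldi, Klingler and Ullmo~\cite[Corollary~1.6]{BKU} proved, in a range of degrees and dimensions which includes $d>N\ge4$, that the union of its strict special subvarieties with non-constant period map is a proper closed algebraic subset. Let $U$ be the complement of this subset in $S^\circ_\C$. By Corollary~\ref{cor:box}(i) it suffices to show that a subvariety $Z$ of smaller monodromy which meets $U$ lies in a single orbit.

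The period map is constant on $Z$. If $Z$ lies in a strict special subvariety, this holds by the choice of $U$. Otherwise $Z$ has the same generic Mumford--Tate group as $S_\C$. By~\cite{Be}, $G$ is the full symplectic or special orthogonal group of the primitive cohomology, so it is almost simple and equals the derived Mumford--Tate group. By Andr\'e's theorem~\cite{An92}, the connected monodromy group of $Z$ is normal in $G$. Being a proper subgroup it is trivial, and the period map is constant by the theorem of the fixed part.

By Griffiths' infinitesimal Torelli theorem~\cite[\S6.3]{Vo}, the kernel of the differential of the period map is the tangent space to the ${\rm GL}_{N+1}$-orbit. So every invariant function on the space of smooth forms is constant on $Z$. Smooth forms are stable, hence such functions separate their orbits, and $Z$ lies in one orbit.
\end{proof}

\section{Two examples}\label{sec:ex}

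Consider the hyperelliptic curves of genus $g$
\[
Y^2=a_0+a_1X+\dots+a_{2g+2}X^{2g+2},\qquad a_i\in\Z,\quad|a_i|\le T .
\]
The general hyperelliptic curve is ordinary in every odd characteristic~\cite{GP}. By Corollary~\ref{cor:box}, all but a proportion $O\bigl((\log T)^C/T\bigr)$ of these curves have ordinary reduction at a set of primes of upper density at least $1-1/\log T$. For a fixed prime $\ell$, Hilbert's irreducibility theorem shows that the $\ell$-adic Galois image is open in ${\rm GSp}_{2g}(\Z_\ell)$ for almost all of them. In every dimension, Serre's conjecture therefore holds for infinitely many abelian varieties over $\Q$ with the largest possible algebraic monodromy group.

Our second example is the Dwork pencil
\[
X_0^{N+1}+\dots+X_N^{N+1}=t\,X_0\cdots X_N .
\]
For odd $p$ its Hasse--Witt matrix is the single polynomial
\[
\alpha_1(t)\equiv\sum_{0\le i<p/(N+1)}\frac{((N+1)i)!}{i!^{\,N+1}}\;t^{\,p-1-(N+1)i}\mod p,
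\]
which is monic and hence non-zero. The base is a curve, so subvarieties of smaller monodromy are points. The number of rational $t$ with numerator and denominator bounded by $T$ has order $T^2$. By Theorem~\ref{thm:fam}, for all but $O\bigl((\log T)^C\bigr)$ of them $\alpha_1(t)$ is a $p$-adic unit for infinitely many $p$, and the limit formula gives the unit root at each of these primes.

For $N=2$ the pencil contains elliptic curves with complex multiplication, which are supersingular at a positive proportion of primes over any field of definition not containing the CM field. The number of such parameters of degree and logarithmic height at most $B$ grows like a positive power of $B$. So the polynomial shape of the bound in Theorem~\ref{thm:fam} cannot be improved, although we have made no attempt to optimize the exponent.

\end{document}
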